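# Arithmetic Gevrey series in several variables: purity, duality and permanence

Claude

*Autonomous unpublished manuscript*

## Introduction

André proved in [A2] that if a holonomic series in one variable is Gevrey of arithmetic type, then all the solutions of its minimal equation inherit this type. This holds at the origin (purity), at every algebraic point when the order is zero (permanence), and at infinity with the opposite order otherwise (duality). The first question he left open [A2, 7.4 a)] is to extend the theory to several variables.

We answer it in every dimension and for every order. We then remove the requirement that the series have a single order, which gives a new result already in one variable. The statements rest on three observations. Throughout, $K=\overline{\mathbb Q}\subset\mathbb C$ and $z=(z_1,\dots,z_d)$.

The first is that "at $0$" and "at $\infty$" must be replaced by a *direction*, that is, a total order $\prec$ on $\mathbb Q^d$ compatible with addition. A monomial $z^m$ is *small* if $m\succ0$. A *series in the direction $\prec$* is a monomial times a power series over $K$ in finitely many small monomials. A *Nilsson series* is a polynomial in the $\log z_i$ with such coefficients.

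The second is that the Gevrey order is a linear form in the exponents. Call a sequence $B_n\ge1$ *moderate* if $\log B_n=O(n)$. For a family $(a_m)$ in a number field, indexed by a lattice of $\mathbb Q^d$, consider the condition

**(G)** *the conjugates and the common denominator of the $a_m$ with $|m|\le n$ are bounded by a moderate sequence.*

Put $\langle x\rangle!=\lfloor x\rfloor!$ for $x\ge0$ and $\langle x\rangle!=1/\lfloor -x\rfloor!$ for $x<0$. A series $\sum a_mz^m$ is *Gevrey of arithmetic type of order* $s\in\mathbb Q^d$ if $a_m/\langle s\cdot m\rangle!$ satisfies (G). Let $\mathrm{NGA}\{z\}_s$ be the ring of Nilsson series whose coefficients are series of this kind. For $d=1$ and $z$ small this is André's ring, with algebraic constants. The order $(-1,\dots,-1)$ gives $E$-functions of several variables, but the $s_i$ may have any signs.

The third is that $s$ defines a grading, through the derivation
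$$\Theta=-\sum s_iz_i\frac{\partial}{\partial z_i}.$$
It extends to an algebraic closure $\Omega$ of $K(z)$. *Homogeneous coordinates of order* $s'\in\mathbb Q^d$ are algebraically independent elements $\zeta_1,\dots,\zeta_d\in\Omega$ with $\Theta\zeta_i=-s_i'\zeta_i$.

A Nilsson series $y$ is *holonomic* if its partial derivatives span a finite-dimensional $K(z)$-vector space. Its *minimal system* consists of all linear differential operators over $K(z)$ that kill it. When we solve this system in coordinates $\zeta$, an embedding of $\Omega$ into the series in $\zeta$ is understood; it is arbitrary.

**THEOREM OF PURITY AND DUALITY.** *Let $y\in\mathrm{NGA}\{z\}_s$ be holonomic. There is a finite set $\Phi\subset\Omega$ of functions satisfying $\Theta\varphi=\varphi$ such that, for all homogeneous coordinates $\zeta$, of order $s'$ say, and every direction for $\zeta$:*

i) *the minimal system of $y$ has a basis of solutions $e^{\varphi_j}y_j$, with $\varphi_j\in\Phi$ and $y_j\in\mathrm{NGA}\{\zeta\}_{s'}$;*

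ii) *if $e^\varphi h$ is a solution, where $\varphi\in\Omega$, $\Theta\varphi=\varphi$ and $h$ is a Nilsson series, then $h\in\mathrm{NGA}\{\zeta\}_{s'}$. In particular, $\varphi_j$ may be replaced by $0$ in* i) *whenever its leading monomial is small.*

For $d=1$, the choices $\zeta=z$, $\zeta=1/z$ and (if $s=0$) $\zeta=z-a$ give the bases of solutions in André's three theorems. His assertion that only $0$ and $\infty$ are nontrivial singularities when $s\ne0$ becomes the following.

**THEOREM ON SINGULARITIES.** *For $y$ as above, there is a Laurent polynomial $\delta\ne0$ with $\Theta\delta=0$ such that the derivatives of $y$ span a finitely generated $K[z^{\pm1},1/\delta]$-module. Hence every local holomorphic solution of the minimal system continues along every path in $(\mathbb C^*)^d$ that avoids $\delta=0$.*

Homogeneity cannot be dropped from the first theorem: $e^{\zeta/(1-\zeta)}$ is not of arithmetic type of any order. In §6 we define a differential ring $\mathrm{Mix}\{z\}$ of holonomic series of *mixed arithmetic type*. It contains the holonomic elements of $\mathrm{NGA}\{z\}_s$ for all $s$ at once.

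**THEOREM OF PERMANENCE.** *Let $y\in\mathrm{Mix}\{z\}$. For any transcendence basis $\zeta$ of $\Omega$ and any direction, the minimal system of $y$ has a basis of solutions $e^{\varphi_j}y_j$, with $\varphi_j\in\Omega$ and $y_j\in\mathrm{Mix}\{\zeta\}$.*

For $d=1$ this extends permanence at every algebraic point from the order $0$ to arbitrary mixtures of orders.

*All statements and proofs remain valid in Siegel's broad sense*, where "moderate" means $\log B_n=o(n\log n)$.

Here is an example. The entire function
$$y=\int_0^1e^{z_1\tau+z_2\tau^2}d\tau=\sum_{i,j\ge0}\frac{z_1^iz_2^j}{i!\,j!\,(i+2j+1)}$$
has order $(-1,-1)$. It satisfies $\partial_2y=\partial_1^2y$ and $(z_1+2z_2\partial_1)y=e^{z_1+z_2}-1$. In a direction where $z_1$ and $z_2/z_1^2$ are small, a basis of solutions of its minimal system is
$$y,\qquad z_2^{-1/2}e^{-z_1^2/4z_2},\qquad\sum_{j\ge0}\frac{(2j)!}{j!}\frac{z_2^j}{(-z_1)^{2j+1}}.$$
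The last series diverges, yet it too has order $(-1,-1)$. In one variable, a negative order excludes exponential factors at the origin. The example shows that this is false for $d\ge2$.

For $d=1$, André's structure theorem was reproved constructively in [FR], studied $p$-adically in [MR], and treated in the broad sense in [L]. In several variables, the order $0$ is the subject of [AB1] and of Di Vizio's extension [DV] of the Chudnovskys' theorem. I know of no earlier purity theorem for $d\ge2$ and $s\ne0$.

As in [A2], we pass to the order $0$ by a formal Laplace transformation. The new difficulty is that the singularities of the transform move with the other variables. In a given direction they may collide or escape to infinity at any rate. We control this by a Fuchs inequality that holds on every valuative disc (4.3).

### Plan

1. Gevrey series of arithmetic type in a direction
2. Holonomy and formal solutions
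3. Connections of type $G$
4. The Laplace transformation and modules of type $E$
5. Purity, duality and singularities
6. Mixed orders and permanence

## 1. Gevrey series of arithmetic type in a direction

1.1. Fix a direction, and let $F$ be the set of series in that direction (see [SST], [AK], [AR] for such series). A *chart* is a system $u=(u_1,\dots,u_d)$ of small monomials whose exponents form a basis of $\mathbb Q^d$.

**LEMMA 1.1.1.** *Every finite set of small monomials lies in the monoid generated by some chart.*

*Proof.* Start from a chart with exponents $m_1,\dots,m_d$, and let $m=\sum a_im_i\succ0$. If $a_i>0>a_j$, put $m'=a_im_i+a_jm_j$. Replace $m_i$ by $m'$ if $m'\succ0$, and $m_j$ by $-m'$ otherwise. The cone spanned by the basis grows, and $m$ has one nonzero coordinate fewer. In the end the coordinates of $m$ have one sign, necessarily positive. Treat the given monomials in turn, then divide the basis by a suitable integer. ∎

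Thus $F$ is the filtered union of the rings $K[[u]][1/u_1\cdots u_d]$. We take charts fine enough that $K(z)\subset K(u)$.

By Dickson's lemma and 1.1.1, each $f\ne0$ in $F$ has a least exponent $\nu(f)$, and $z^{-\nu(f)}f$ is a unit of $K[[u]]$ in a fine enough chart. So $F$ is a field with a valuation $\nu$ and residue field $K$. Applying this to a discriminant and using the Abhyankar–Jung theorem, we see that $F$ is algebraically closed. With $\theta_i=z_i\partial/\partial z_i$, we have $\nu(\theta_if)\succeq\nu(f)$.

1.2. For $k\in\mathbb Z$, write $(a)_k$ for the rational function $\Gamma(a+k)/\Gamma(a)$ of $a$.

**LEMMA 1.2.1.** i) *If $\ell_1,\dots,\ell_r$ are rational affine forms with constant sum, then $\prod_j\langle\ell_j(m)\rangle!$ and its inverse satisfy* (G).

ii) *Let $a\in\mathbb Q\setminus\mathbb Z$. Each Taylor coefficient in $\varepsilon$ of $((a+\varepsilon)_k/\langle k\rangle!)^{\pm1}$ satisfies* (G), *as a family indexed by $k\in\mathbb Z$.*

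*Proof.* For $|x|\le Cn$ we have $\log\langle x\rangle!=x\log n+O(n)$. Only primes $p\le Cn$ occur in $\langle x\rangle!$, with exponent $x/(p-1)+O(\log n/\log p)$. The main terms cancel in i), and Chebyshev's bound gives $\prod_{p\le Cn}n^{O(1)}=e^{O(n)}$.

For $|k|\le n$, the same estimates hold for $(a)_k$, except at the primes dividing the denominator of $a$, where the exponent is $O(n)$. The $j$-th Taylor coefficient of $((a+\varepsilon)_k/(a)_k)^{\pm1}$ is a signed sum of $O(n^j)$ products of $j$ numbers $1/(a+i)$ with $|i|\le n$. These numbers have a common denominator $e^{O(n)}$. ∎

If $m',m''$ lie in the supports of two given series, then $|m'|+|m''|=O(|m'+m''|+1)$. Apply i) to $s\cdot m'$, $s\cdot m''$ and $-s\cdot(m'+m'')$. It follows that $\mathrm{NGA}\{z\}_s$ is a ring. It contains the monomials and is stable under differentiation.

## 2. Holonomy and formal solutions

2.1. Let $\mathcal R$ be the differential ring
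$$\mathcal R=\bigoplus_{\psi,\gamma}e^\psi z^\gamma F[\log z].$$
Here $\psi$ runs over the series all of whose exponents are $\prec0$, and $\gamma$ over a $\mathbb Q$-linear complement of $\mathbb Q^d$ in $K^d$. If $\varphi\in F$ has no constant term, $e^\varphi\in\mathcal R$ is defined by expanding the exponential of its small terms.

The ring of constants of $\mathcal R$ is $K$. Indeed, let $e^\psi z^\gamma h$ be a nonzero constant, and let $h_0$ be a coefficient of $h$ of top logarithmic degree. Then $\theta_i\psi+\gamma_i+\theta_ih_0/h_0=0$ for all $i$, which forces $\psi=0$ and $\gamma=0$. The constants of $F[\log z]$ are plainly $K$.

2.2. A *connection* over a function field $E/K$ is a finite-dimensional $E$-vector space with an integrable action of the $K$-derivations of $E$. A *solution* of a connection $M$ over $K(z)$ is a horizontal $K(z)$-linear map $M\to\mathcal R$.

**PROPOSITION 2.2.1.** *Every connection over $K(z)$ has an invertible fundamental matrix with entries in $\mathcal R$.*

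*Proof.* We use the existence of good formal structures ([K2, §8.1], [Mo]), in the following form. There is a smooth proper model $X$ of $K(z)$ on which, at each closed point and in suitable local coordinates $q$, the connection has a formal fundamental matrix
$$H\,q_1^{C_1}\cdots q_d^{C_d}\,e^{\Psi}.$$
Here $H$ is invertible and $\Psi$ is diagonal over $K[[q^{1/N}]][1/q_1\cdots q_d]$. The $C_i$ are constant and commute with each other and with $\Psi$.

The centre of $\nu$ on $X$ is a closed point, since the residue field is $K$. For a fine enough chart, its local ring maps to $K[[u]]$ by a local homomorphism, and each $q_i^{1/N}$ is a small monomial times a unit. Substitute these series in the matrix above. The logarithms, powers and exponentials that arise exist in $\mathcal R$, up to constants that may be dropped. ∎

So the solutions of $M$ form a $K$-vector space of dimension $\operatorname{rk}M$. By counting dimensions, *every solution of a subconnection extends to $M$*.

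2.3. For $f\in\mathcal R$, let $M_f$ be the $K(z)$-span of the derivatives of $f$. We call $f$ holonomic if $M_f$ is finite-dimensional. The solutions of its minimal system are then the values at $f$ of the solutions of $M_f$.

Holonomy is preserved by sums and products, and is unaffected by finite extensions of $K(z)$. The operators $\partial/\partial\log z_i$ on $F[\log z]$ commute with all differential operators. By descending induction on the logarithmic degree, the coefficients in $F$ of a holonomic Nilsson series are therefore holonomic.

## 3. Connections of type $G$

3.1. We recall the intrinsic form of Galochkin's condition (cf. [AB1], [DV]). Let $M$ be a connection over $E$ with basis $\mathbf e$, and let $z$ be a transcendence basis of $E$. Choose a number field $L$, a ring $O=O_L[1/N]$, and an étale $O[z]$-algebra $R$ with $\operatorname{Frac}(R\otimes_OK)=E$ that contains the entries of the connection matrices. Write $\partial^m\mathbf e/m!=G_m\mathbf e$.

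We say that $M$ is *of type $G$* if, for some such choice, there is a moderate sequence of integers $D_n$ such that $D_nG_m$ has entries in $R$ for $|m|\le n$. By Leibniz's rule, this means that $D_n\partial^m/m!$ preserves the $R$-span of $\mathbf e$ for $|m|\le n$.

**LEMMA 3.1.1.** *Type $G$ can be tested with any $\mathbf e$ and $z$. It is preserved by subquotients, direct sums, tensor products and duals, and by extension and restriction of scalars along a finite extension of function fields.*

*Proof.* The condition persists when $L$ and $N$ are enlarged and $R$ is localized, so any two choices can be compared over one ring $R$. It says that $D_nU$ is integral, where $U=\sum_{|m|\le n}G_m\xi^m$ is the Taylor matrix, with $\xi=1\otimes z-z\otimes1$. As a matrix over the $n$-th infinitesimal neighbourhood of the diagonal, $U$ does not depend on $z$. A change of basis in $\mathrm{GL}(R)$ preserves its integrality.

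In a basis adapted to a subconnection, $U$ is block triangular. Sums and tensor products of connections give sums and tensor products of Taylor matrices. The inverse of $U$ is obtained by exchanging the two factors of $R\otimes R$, which settles duals. A finite extension spreads out to a free finite étale $R$-algebra, on which the same coordinates $z$ can be used. ∎

For $E=K(z)$, Gauss's lemma turns the condition into $|D_nG_m|_v\le1$ for $|m|\le n$. Here $|\cdot|_v$ is the Gauss norm, and $v$ runs over the finite places outside a fixed finite set.

**THEOREM 3.2** (Chudnovsky, Di Vizio). *If $g\in K[[u]]$ is holonomic and its coefficients satisfy* (G), *then $M_g$ is of type $G$ over $K(u)$.*

We give a proof, following the method of [CC], in order to cover the broad sense as well.

*Proof.* Let $Y$ be a column of $r$ derivatives of $g$ forming a basis of $M_g$. Write $\partial_iY=A_iY$ and $\nabla_i=\partial_i-A_i$. Choose $T\ne0$ such that $T$ and the $TA_i$ have entries in $O_L[u]$, of degree at most $\kappa$. Fix $\eta>0$ with $r((1+\eta)^d-1)<1/2$.

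For large $n$, Siegel's lemma gives $Q\ne0$ in $O_L[u]$, of degree at most $n$ and moderate size, such that $QY$ has no term of degree in $(n,(1+\eta)n]$. Multiply $Q$ by the common denominator of the coefficients of $Y$ up to degree $(1+\eta)n$. Let $P$ be the part of $QY$ of degree at most $n$.

The vector $T^{|m|}\nabla^mP/m!$ is polynomial of degree at most $n+\kappa|m|$. It agrees with $T^{|m|}(\partial^mQ/m!)Y$ up to degree $(1+\eta)n-|m|$. So it has integral coefficients for $|m|\le\eta n/(\kappa+1)$.

We claim that, for large $n$, the $\nabla^mP$ with $|m|<r$ span $K(u)^r$. Otherwise they span a proper $\nabla$-stable subspace $V$. Its top exterior power is a subconnection of rank one of $\bigwedge(K(u)^r,\nabla)$. Such subconnections fall into finitely many isomorphism classes, and morphisms between two connections form a finite-dimensional $K$-space. Hence $V$ has Plücker coordinates of bounded degree, and is killed by a row $\lambda\ne0$ of polynomials of bounded degree. From $\lambda P=0$ we get $\operatorname{ord}(\lambda Y)>\eta n$. This is impossible for large $n$, since $\lambda Y\ne0$ lies in a fixed finite-dimensional space of series.

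Let $B$ be an invertible matrix made of $r$ of these columns. Leibniz's rule gives
$$G_mB=\sum_{j\le m}(-1)^{|j|}\frac{\partial^{m-j}}{(m-j)!}\Big(\frac{\nabla^jB}{j!}\Big).$$
Hence $|G_m|_v\le|\det B|_v^{-1}$ whenever $|T|_v=1$ and $|m|\le\eta n/(\kappa+1)-r$. The polynomial $T^{r^2}\det B$ has integral coefficients of moderate size. The norm of a nonzero coefficient is the required denominator. ∎

**THEOREM 3.3.** *Let $M$ be of type $G$ over $K(z)$. In every direction, $M$ has a fundamental matrix $H\,u_1^{C_1}\cdots u_d^{C_d}$, where $u$ is a chart, the $C_i$ are commuting nilpotent constant matrices, and $H\in\mathrm{GL}_r(F)$ has entries in $\mathrm{NGA}\{z\}_0$.*

For $d=1$ this is proved in [A1, V]. The projectors below are modelled on operators used by Kedlaya [K1, §3].

*Proof.* In a fine enough chart, a common denominator of the connection matrices is a monomial times a polynomial $\Delta(u)$ with $\Delta(0)=1$. Near $u=0$, the poles thus lie on $u_1\cdots u_d=0$.

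Restrict $M$ to a general line over $K$ on which only $u_i$ varies. The solutions at an ordinary point are $G$-functions. By the André–Chudnovsky–Katz theorem, the minimal operator of a $G$-function is Fuchsian with rational exponents ([A2, 3.2–3.4]; [L, Théorème 1] in the broad sense). The scalar equation of a cyclic vector specializes to general lines. So $M$ is regular along $u_i=0$, with constant rational exponents. After extracting roots of the $u_i$, the exponents are integers.

A connection that is regular along a normal crossing divisor, with integer exponents, extends to a vector bundle with logarithmic poles and nilpotent residues ([D, II.5]; over $K$, [AB2, I.4]). After a change of basis over $K(u)$ and a change of $\Delta$, the system therefore reads $\theta_iY=A_iY$. Here $\theta_i=u_i\partial/\partial u_i$, the $A_i$ have entries in $O[u,1/\Delta]$, and the $C_i=A_i(0)$ are nilpotent and commute. Rational functions lie in $\mathrm{NGA}\{z\}_0$, so it suffices to treat this system.

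Its fundamental matrix is $Y=Hu^C$ with $H(0)=1$. The homogeneous parts of $H$ are determined by
$$\big(n-\operatorname{ad}\textstyle\sum_iC_i\big)H_{(n)}=\sum_{j\ge1}\big(\sum_iA_i\big)_{(j)}H_{(n-j)}.$$
The inverse of the operator on the left has norm $O(\max(1,|n|_v^{-2r}))$ at each place $v$. So the coefficients of $H$, and likewise of $H^{-1}$, grow at most geometrically at each place. It remains to bound their denominators over $O$.

Let $P_n$ be the polynomial of degree less than $r(n+1)$ with
$$P_n\equiv1\bmod X^r,\qquad P_n\equiv0\bmod(X-k)^r\quad(1\le k\le n).$$
It is $\binom{X-1}{n}^r$ times the truncation modulo $X^r$ of $\binom{X-1}{n}^{-r}$. Put $l_n=\operatorname{lcm}(1,\dots,n)^{r-1}$. Then $l_nP_n$ is integer-valued. Hence $l_n^d\prod_iP_n(\theta_i)$ is a $\mathbb Z$-linear combination of the operators $\binom{\theta}{m}=u^m\partial^m/m!$ with $|m|\le dr(n+1)$. Therefore
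$$\prod_iP_n(\theta_i)\,Y=B_nY,$$
where $l_n^dD_{dr(n+1)}B_n$ has entries in $O[u,1/\Delta]\subset O[[u]]$, for a suitable $O$ independent of $n$.

On the other hand, $\prod_iP_n(m_i+C_i)$ equals $1$ for $m=0$ and $0$ for $0<|m|\le n$. So $B_nH\equiv1$ modulo terms of degree greater than $n$, and the coefficients of $H^{-1}$ satisfy (G). The same argument for the dual connection gives the result for $H$. ∎

**COROLLARY 3.4.** *For $f\in\mathcal R$, the space $M_f$ is a connection of type $G$ if and only if $f$ is a holonomic element of $\mathrm{NGA}\{z\}_0$.*

*Proof.* Necessity is 3.3. For sufficiency, apply 3.2 in a chart to the coefficients of $f$, which are holonomic by 2.3. Monomials and the $\log z_i$ generate connections of type $G$, and we conclude by 3.1.1. ∎

In particular, algebraic functions lie in $\mathrm{NGA}\{z\}_0$.

## 4. The Laplace transformation and modules of type $E$

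4.1. Suppose $s\ne0$. Choose monomials $t,x_1,\dots,x_{d-1}$ whose exponents form a basis of $\mathbb Q^d$, with $\Theta t=t$ and $\Theta x_i=0$. In these variables $\Theta=t\partial_t$, and the order is $(-1,0,\dots,0)$.

Let $\mathcal R'\subset\mathcal R$ be spanned by the elements $e^\psi z^\gamma h$ for which $\Theta\psi=0$ and no exponent of $t$ in $z^\gamma h$ is an integer. Choose a representative $a$ of each nonzero class in $K/\mathbb Z$. Define $f\mapsto f^+$ on $\mathcal R'$ term by term, leaving functions of $x$ unchanged, by comparing the coefficients of $\varepsilon^j$ in
$$(t^{a+k-1+\varepsilon})^+=(a+\varepsilon)_k\,w^{-a-k-\varepsilon}\qquad(k\in\mathbb Z).$$
The values lie in the ring $\mathcal R$ of the variables $(w,x)$, for the direction in which $1/w$ takes the place of $t$. The map commutes with $K(x)$ and with the $\partial/\partial x_i$, and
$$(tf)^+=-\partial_wf^+,\qquad(\partial_tf)^+=wf^+.$$

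**PROPOSITION 4.1.1.** *The map $f\mapsto f^+$ is injective and preserves holonomy. Moreover $f\in\mathrm{NGA}\{z\}_s$ if and only if $f^+\in\mathrm{NGA}\{w,x\}_0$.*

*Proof.* For fixed $a,k,m$, the map acts on the coefficients of $t^{a+k-1}x^m\log^jt$ by an invertible triangular matrix. Its entries are fixed multiples of Taylor coefficients of $(a+\varepsilon)_k$. Those of its inverse are fixed multiples of Taylor coefficients of $1/(a+\varepsilon)_k$. Injectivity follows, and 1.2.1 gives the last assertion.

Let $f$ be holonomic. The operators of total degree at most $n$ in the Weyl algebra send $f$ into a $K$-space of dimension $O(n^d)$. The same is then true of $f^+$. For each partial derivative $\partial$, there are $\gg n^{d+1}$ operators $w^ax^m\partial^j$ of degree at most $n$. So $f^+$ satisfies an ordinary differential equation in each variable. ∎

4.2. For a function field $k/K$, let $W_k$ be the ring generated by $k[t]$ and its $K$-derivations. For a $W_k$-module $\Lambda$, put $\Lambda^+=k(w)\otimes_{k[w]}\Lambda$, where $w$ acts by $\partial_t$ and $\partial_w$ by $-t$. We say that $\Lambda$ is *of type $E$* if $\Lambda^+$ is a connection of type $G$ over $k(w)$.

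By 3.4 and 4.1.1, we have the following criterion.

(4.2.1) *Let $f\in\mathcal R'$ be holonomic. Then $W_{K(x)}f$ is of type $E$ if and only if $f\in\mathrm{NGA}\{z\}_s$.*

**LEMMA 4.2.2.** *Type $E$ is preserved by subquotients, by extension and restriction of scalars along finite extensions of $k$, and by twisting by $e^{ct}$ with $c\in k$. It is unchanged if $t$ is replaced by $t'=t/b$ with $b\in k^*$.*

*Proof.* The functor $\Lambda\mapsto\Lambda^+$ is exact and commutes with both changes of scalars, so 3.1.1 applies to these operations.

Let $D$ be a derivation of $k$, extended by $Dt=0$. The twist replaces $\partial_t$ and $D$ by $\partial_t+c$ and $D+D(c)t$. On $\Lambda^+$ it replaces $w$ and $D$ by $w+c$ and $D-D(c)\partial_w$. This is a change of coordinate in $k(w)$.

For the last assertion, put $w'=bw$ and $\beta=D(b)/b$. The extension of $D$ that kills $t'$ is $D+\beta t\partial_t$. It acts on $\Lambda^+$ as $D-\beta w\partial_w-\beta$, and $D-\beta w\partial_w$ is the extension that kills $w'$. So the two connections differ by the change of coordinate $w'=bw$ and conjugation by $b$. ∎

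4.3. Let $f\ne0$ be a holonomic element of $\mathcal R'\cap\mathrm{NGA}\{z\}_s$. Let
$$P=\sum_{j=0}^rb_j(w)\,\partial_w^{\,r-j},\qquad b_j\in K(x)[w],\quad b_0\neq0,$$
be an operator of least order killing $f^+$. Then $f$ is killed by
$$\check P=\sum_{j=0}^rb_j(\partial_t)(-t)^{r-j}.$$

Let $\bar k$ be the algebraic closure of $K(x)$ in $\Omega$. It is the field of constants of $\Theta$, as one sees by applying $\Theta$ to a minimal polynomial over $K(t,x)$. Choose a transcendence basis $x'$ of $\bar k$, a direction for $x'$, and an embedding of $\bar k$ into the series in $x'$. This gives a valuation $\nu$ on $\bar k$.

Let $c\in\bar k$, and let $\rho$ lie in an ordered $\mathbb Q$-vector space containing the value group. Put
$$\nu_{c,\rho}\Big(\sum p_i(w-c)^i\Big)=\min_i\,(\nu(p_i)+i\rho).$$

**PROPOSITION 4.3.1.** *For all such choices and all $j$, we have $\nu_{c,\rho}(b_j)+j\rho\succeq\nu_{c,\rho}(b_0)$.*

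*Proof.* Put $\omega=w-c$. Order the monomials $\omega^ix'^m$ by $i\rho+\nu(x'^m)$, and break ties by $i$. This is a direction for $(\omega,x')$ that extends the given one. Let $F'$ be its field of series.

Let $k$ be a finite extension of $K(x)$ containing $x'$ and $c$. By 3.4 and 3.1.1, the connection $k\otimes M_{f^+}$ is of type $G$ over $K(\omega,x')$. By 3.3, its base change to $F'$ is an iterated extension of trivial connections. So is its quotient $F'\otimes_{K(w,x)}M_{f^+}$. Hence the $\partial_\omega$-submodule generated by $f^+$ has trivial composition factors of rank one.

With $\theta=\omega\partial_\omega$, the monic operator $\omega^rb_0^{-1}P$ is therefore a product of factors $\theta-\theta h/h$ with $h\in F'^*$. These have coefficients in the valuation ring of $F'$, which is stable under $\theta$. Since $\omega^i\partial_\omega^i=\theta(\theta-1)\cdots(\theta-i+1)$, every $\omega^jb_j/b_0$ lies in that ring. Forgetting the tie-break gives the inequality. ∎

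Taking $\rho$ below the whole value group gives $\deg b_j+j\le\deg b_0$. Hence:

(4.3.2) *The leading coefficient of $\check P$, as an operator in $\partial_t$, lies in $K(x)^*t^r$.*

Moreover $\deg b_0>0$, since otherwise $t^rf=0$.

## 5. Purity, duality and singularities

5.1. *Reductions.* Let $y$ and $\zeta$ be as in the theorem of purity and duality. We seek solutions in the ring $\mathcal R$ of the variables $\zeta$.

Suppose $s=0$. Then $M_y$ is of type $G$ by 3.4. A solution generates over $K(\zeta)$ a subquotient of $K(z,\zeta)\otimes M_y$. It therefore lies in $\mathrm{NGA}\{\zeta\}_0$, by 3.1.1 and 3.4. The theorem on singularities is trivial in this case. From now on $s\ne0$.

Write $y=\sum y^{(i)}$ according to the classes of the exponents modulo $\mathbb Z^d$. An operator kills $y$ if and only if it kills every $y^{(i)}$, so $M_y$ embeds in $\bigoplus M_{y^{(i)}}$. By 2.2, each solution for $y$ is a sum of solutions for the $y^{(i)}$. The projections onto the summands of $\mathcal R$ commute with differential operators. For both i) and ii), we may thus assume that $y\neq0$ has its exponents in a single class.

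The map from $K(z^{1/N})\otimes M_y$ to Nilsson series is then injective, because the $N^d$ standard basis monomials lie in distinct classes. Fix compatible roots of the $z_i$ in $\Omega$. It follows that *a solution $\tilde y$ is killed by every operator over $K(t,x)$ that kills $y$*.

Finally, choose monomials $t',x'$ in $\zeta$ as in 4.1. Then $x'$ is a transcendence basis of $\bar k$, and $t/t'\in\bar k$.

5.2. *The exponential factors.* Choose $\alpha\in\mathbb Q$ with $f=t^\alpha y\in\mathcal R'$. Let $P$ be as in 4.3, and let $S\subset\bar k$ be the set of roots of $b_0$. Put
$$\Phi=\{ct:c\in S\}.$$
This set depends neither on $\zeta$ nor on the direction. By 2.2.1 there is a basis of solutions of the form $e^\psi\zeta^\gamma h$, with $h$ a Nilsson series.

**PROPOSITION 5.2.1.** *For such a solution $\tilde y\neq0$, there is $c\in S$ such that $e^{-ct}\tilde y=e^{\psi_0}\zeta^\gamma h_0$, where $\Theta\psi_0=0$ and $h_0$ is a Nilsson series.*

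*Proof.* For $g=e^\psi\zeta^\gamma h'$, let $\nu(g)$ be the least valuation of a coefficient of the Nilsson series $h'$. Put $\lambda=\Theta\psi/t$. Since $\partial_t=t^{-1}\Theta$,
$$\nu(\partial_tg-\lambda g)\succeq\nu(g)-\nu(t).$$
Choose $c\in S$ for which $\rho=\nu(\lambda-c)$ is maximal. We claim that $\rho+\nu(t)\succeq0$.

Suppose not. For every $c'\in S$ we then have $\nu(\lambda-c')\preceq\rho\prec-\nu(t)$, whence
$$\nu((\partial_t-c')g)=\nu(\lambda-c')+\nu(g).$$
By the maximality of $\rho$,
$$\nu(\lambda-c')=\min(\rho,\nu(c-c'))=\nu_{c,\rho}(w-c').$$
Factoring $b_0$, we see that $b_0(\partial_t)$ shifts valuations by exactly $\nu_{c,\rho}(b_0)$. Expanding $b_j$ in powers of $w-c$, we see that $b_j(\partial_t)$ shifts them by at least $\nu_{c,\rho}(b_j)$.

Now consider the equation $\check P(t^\alpha\tilde y)=0$. By 4.3.1, the valuation of its $j$-th term exceeds that of its $0$-th term by at least $-j(\rho+\nu(t))$. This is positive for $j\ge1$, so the sum cannot vanish. The claim follows.

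The claim says that $\nu(\Theta(\psi-ct))\succeq0$. Every monomial is an eigenvector of $\Theta$. So the terms of $\psi-ct$ with exponent $\prec0$ are killed by $\Theta$, and we take $\psi_0$ to be their sum. ∎

5.3. *The arithmetic type.*

**PROPOSITION 5.3.1.** *Let $\tilde y$ be a solution and $c\in\bar k$. Suppose that $g=e^{-ct}\tilde y$ has the form $e^{\psi_0}\zeta^\gamma h_0$, with $\Theta\psi_0=0$ and $h_0$ a Nilsson series. Then $g\in\mathrm{NGA}\{\zeta\}_{s'}$.*

*Proof.* Choose $\alpha\in\mathbb Q$ anew, so that $t^\alpha y$ and $t'^\alpha g$ lie in the spaces $\mathcal R'$ of their respective variables. This excludes only finitely many classes modulo $\mathbb Z$. Let $k\subset\bar k$ be a finite extension of $K(x)$ containing $x'$, $c$, $t/t'$ and $t^\alpha/t'^\alpha$.

By (4.2.1), $\Lambda=W_{K(x)}t^\alpha y$ is of type $E$. By 5.1, $W_kt^\alpha\tilde y$ is a quotient of $k\otimes\Lambda$. Its twist by $e^{-ct}$ is $W_kt^\alpha g=W_kt'^\alpha g$. By 4.2.2, this module is of type $E$ with respect to $t$, hence also with respect to $t'$.

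Restrict scalars to $K(x')$ and pass to the submodule generated by $t'^\alpha g$. This is again of type $E$. Since $t'^\alpha g$ is a product of holonomic elements, (4.2.1) in the variables $\zeta$ gives the result. ∎

Propositions 5.2.1 and 5.3.1 prove part i) of the theorem. Part ii) is 5.3.1 with $c=\varphi/t$.

5.4. *Singularities.* The geometric fact behind the second theorem is that Fourier transforms of regular holonomic modules are smooth outside a cone; see [IT]. Here it follows from (4.3.2) and the next lemma.

**LEMMA 5.4.1.** *Let $k$ be a field of characteristic $0$. Let $V$ be a torsion-free $k[t^{\pm1}]$-module of finite rank with a compatible action of $\partial_t$. If $V$ is a sum of finitely generated stable submodules, then $V$ is finitely generated and free.*

*Proof.* Let $V'\subset V''$ be finitely generated stable submodules of full rank. The annihilator of $V''/V'$ is a nonzero ideal stable under $\partial_t$, hence the unit ideal. So $V'=V''$, and therefore $V=V'$. ∎

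Let $\Lambda$ be the $K(x)[t^{\pm1}]$-span of the derivatives of $y$ with respect to $t$ and $x$. Each derivative $y'$ is a holonomic element of $\mathrm{NGA}\{z\}_s$. Applying (4.3.2) to $t^\alpha y'$ shows that $y'$ lies in a finitely generated submodule stable under $\partial_t$. By the lemma:

(5.4.2) *$\Lambda$ is free of finite rank over $K(x)[t^{\pm1}]$.*

In a basis of $\Lambda$, the connection matrices and the coordinates of $y$ have entries in $K[t^{\pm1},x^{\pm1},1/\delta_0]$, for some $\delta_0\ne0$ in $K[x]$. Choose $N$ with $t,x\in K[z^{\pm1/N}]$, and let $\delta$ be the norm of $\delta_0$ down to $K[z^{\pm1}]$. Then $\Theta\delta=0$.

The $K[z^{\pm1/N},1/\delta]$-span of the basis is stable under differentiation and contains $y$. It is finitely generated over the noetherian ring $K[z^{\pm1},1/\delta]$. This proves the theorem on singularities. ∎

## 6. Mixed orders and permanence

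6.1. Let $t$ now be a new variable. Extend a direction for $z$ to $(t,z)$ by comparing first the exponents of $z$, then those of $t$. Thus $t$ is small, and $t^ez^m$ is small whenever $z^m$ is. Let $\mathcal Z\{z\}$ be the ring of holonomic elements of $\mathrm{NGA}\{t,z\}_{(-1,0,\dots,0)}$.

Call an element
$$Z=\sum_{m,k}Z_{m,k}(t)\,z^m(\log z)^k$$
of this ring *admissible* if each $Z_{m,k}$ is a linear combination of monomials $t^e$ with $|e|\le C(|m|+1)$, for some constant $C$. We define
$$\mathrm{Mix}\{z\}=\{Z(1,z):Z\text{ admissible}\}.$$

This is a differential ring containing the $\log z_i$. It contains every holonomic series $\sum a_mz^m$ of arithmetic type of any order $s$: take $Z=\sum a_mt^{-s\cdot m}z^m$.

For $d=1$ it thus contains $e^z/(1-z)$ and $e^{z+z^2}$. It also contains $Y(z,\dots,z)$ for every holonomic arithmetic Gevrey power series $Y$ in any number of variables. For this take $Z=Y(t^{-s_1}z,t^{-s_2}z,\dots)$, which is holonomic because algebraic substitutions preserve holonomy [Li].

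**LEMMA 6.1.1.** *Every $h\in\mathcal Z\{z\}$ is a finite sum $\sum E_i(t)H_i$, where the $E_i\in\mathrm{NGA}\{t\}_{-1}$ are holonomic and the $H_i$ are admissible.*

*Proof.* After multiplying by a monomial, write $h=\sum_{m\in\mathbb N^d,\,k}h_{m,k}(t)u^m(\log u)^k$ in a chart $u$ for $z$. The $h_{m,k}$ lie in $\mathrm{NGA}\{t\}_{-1}$.

They are holonomic. Indeed, $h$ is killed by a nonzero operator $\sum_lu^lP_l(t,\partial_t)$. Let $l_0$ be its least index in the degree-lexicographic order. Then $P_{l_0}h_{m,k}$ is a differential expression in earlier coefficients, and induction applies. Let $V$ be the $K[t^{\pm1}]$-span of all the $h_{m,k}$ and their derivatives.

The series $h$ is also killed by a nonzero operator $\sum_{i\ge0}Q_i(t,u,\epsilon)$, where $\epsilon=\sum u_l\partial/\partial u_l$. We take $Q_i$ polynomial and homogeneous in $u$ of degree $i_0+i$, with $Q_0\ne0$. Let $h_{(n)}$ be the part of $h$ of degree $n$ in $u$. On it $\epsilon$ acts as $n+J$, where $J=\sum\partial/\partial\log u_l$ is nilpotent of bounded index. So
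$$Q_0(t,u,n+J)\,h_{(n)}=-\sum_{i\ge1}Q_i(t,u,n-i+J)\,h_{(n-i)}.$$
For $n\ge n_0$ we have $Q_0(t,u,n)\ne0$, and the operator on the left is invertible. Hence $h_{(n)}$ is a $K(t,u)[\log u]$-linear combination of the $h_{m,k}$ with $|m|<n_0$. The coefficients have degree $O(n)$ as rational functions of $t$.

Series in $t$ that are independent over $K(t)$ remain so over $K(t,u)$. So $V$ has finite rank. By (5.4.2) and 5.4.1, it has a finite basis $E_1,\dots,E_q$. Write $h=\sum E_iH_i$, where the coefficients of $H_i$ lie in $K[t^{\pm1}]$. By the degree bound, the exponents of $t$ in the coefficient of $u^m$ are $O(|m|+1)$. In particular the $H_i$ are Nilsson series. It remains to show that they lie in $\mathcal Z\{z\}$.

Let $\sigma_1,\dots,\sigma_q$ be a basis of solutions of $K(t)\otimes V$ at $t=0$. By purity in one variable, the $\sigma_l(E_i)$ are holonomic elements of $\mathrm{NGA}\{t\}_{-1}$. The Nilsson series $h^{(l)}=\sum_i\sigma_l(E_i)H_i$ arises by applying $\sigma_l$ to each coefficient of $h$. It therefore solves the minimal system of $h$. By part ii) of the theorem of purity and duality, $h^{(l)}\in\mathcal Z\{z\}$.

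The determinant of $(\sigma_l(E_i))$ is a nonzero Nilsson series with logarithmic derivative in $K[t^{\pm1}]$. So it equals $ct^\gamma e^{p(t)}$, with $p$ a polynomial. Since it lies in $\mathrm{NGA}\{t\}_{-1}$, the entire function $e^{p}$ has order at most $1$, and $\deg p\le1$. The inverse of the determinant thus lies in $\mathcal Z\{z\}$, and Cramer's rule gives $H_i\in\mathcal Z\{z\}$. ∎

Elements of $\mathrm{NGA}\{t\}_{-1}$ converge for all $t>0$. By the lemma, setting $t=1$ in each coefficient defines a ring homomorphism
$$\mathrm{ev}:\mathcal Z\{z\}\to\mathbb C\otimes_K\mathrm{Mix}\{z\}.$$
It commutes with the $\partial/\partial z_i$.

6.2. *Proof of the theorem of permanence.* Let $y=Z(1,z)$ with $Z$ admissible. By (5.4.2), the derivatives of $Z$ span a free $K(z)[t^{\pm1}]$-module $\Lambda$, with a basis $\lambda_1,\dots,\lambda_r$. Then $\Lambda_1=\Lambda/(t-1)\Lambda$ is a connection over $K(z)$. Setting $t=1$ shows that $y$ is holonomic and that $M_y$ is a subquotient of $\Lambda_1$. By 2.2, it suffices to find solutions of $\Lambda_1$ that span its solution space, each with values in some $e^\varphi\mathrm{Mix}\{\zeta\}$, $\varphi\in\Omega$.

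The coordinates $(t,\zeta)$ are homogeneous for $Z$, whatever $\zeta$ is. By the theorem of purity and duality, $\Lambda$ has a basis of solutions $\sigma_1,\dots,\sigma_r$ with
$$\sigma_j(\Lambda)\subset e^{c_jt}\mathcal Z\{\zeta\},\qquad c_j\in\Omega.$$
Here we use that $\mathcal Z\{\zeta\}$ is a differential $\Omega[t^{\pm1}]$-algebra. It contains $e^{at}$ for $a\in K$, so we may assume that $c_j$ has no constant term. The maps
$$\tau_j(\lambda)=e^{c_j}\,\mathrm{ev}\big(e^{-c_jt}\sigma_j(\lambda)\big)$$
are solutions of $\Lambda_1$ with values in $\mathbb C\otimes e^{c_j}\mathrm{Mix}\{\zeta\}$.

They are linearly independent over $\mathbb C$. Indeed, $\Delta=\det(e^{-c_jt}\sigma_j(\lambda_i))$ is nonzero, and $\partial_t\Delta\in\Omega[t^{\pm1}]\Delta$. If $\mathrm{ev}\,\Delta=0$, then $\mathrm{ev}\,\partial_t^n\Delta=0$ for all $n$. Every coefficient of $\Delta$ is analytic at $t=1$, so this would give $\Delta=0$.

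The $\tau_j$ therefore form a basis of the complexified solution space of $\Lambda_1$. Composing them with $K$-linear forms $\mathbb C\to K$ gives the required spanning set. ∎

6.3. *Remarks.* a) In particular, for a series of mixed type in one variable, the formal exponents of the minimal equation are rational at every point of $\mathbb P^1(K)$.

b) The results here are formal. We do not treat the summation of the divergent series that occur when $d\ge2$.

c) The theorems hold in the strict sense and in the broad sense separately. Whether the two senses agree for holonomic series [A2, 2.3.1] is not decided here.
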